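\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Thm]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\SN}{\mathfrak{S}}
\newcommand{\mm}{\mathfrak{m}}

\title[The Entanglement Entropy of a Radiating Black Hole]{The Growth of the Fermionic Entanglement Entropy of a Radiating Black Hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the entanglement entropy of a Dirac field across the horizon of a black hole formed by collapse grows linearly in time, at the rate predicted by Zurek and Page. The result holds for non-extreme Kerr-Newman black holes, for all R\'enyi indices, and for Hadamard states which are stationary near spatial infinity. It includes all angular momentum modes and needs no ultraviolet cutoff. For the mutual information between black hole and radiation, the state need not be quasi-free. In a model of evaporation, we deduce that the entanglement exceeds the Bekenstein-Hawking entropy once the horizon has lost half of its area.
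\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A black hole formed by gravitational collapse emits thermal radiation~\cite{Haw75}. The emitted quanta are entangled with partners behind the horizon, and Hawking argued that this entanglement grows for as long as the radiation lasts~\cite{Haw76}. Since the horizon shrinks in the meantime, the entanglement entropy should eventually exceed the Bekenstein-Hawking entropy. This is the \emph{information paradox} in the form given by Page~\cite{Page93, Page13}. It rests on a statement about quantum fields in curved spacetime, namely that the entropy grows steadily and at a definite rate. Our purpose is to prove this statement for Dirac fields in four dimensions.

The expected rate was obtained by Zurek~\cite{Zurek} and Page~\cite{Page83}, who treated the outgoing modes as independent thermal oscillators. The entanglement entropy itself has been computed in two-dimensional models~\cite{HLW, FPST}; for the role of greybody factors in the recent physics literature see~\cite{AMS, HKLT}. On the mathematical side, the Hawking effect is established as a statement on the late-time limit of local expectation values~\cite{FH, Bachelot, Haefner}. Such a limit does not control the entropy, which is nonlocal, ultraviolet divergent and involves infinitely many angular modes. Finster and Lottner~\cite{FL} computed the divergent part of the entanglement entropy of the Schwarzschild horizon in a static state, for finitely many angular modes and R\'enyi index $\kappa>\frac23$. They asked what happens for a collapsing star, for rotating black holes and for thermal states. We treat these three situations and determine the time-dependent part of the entropy. To our knowledge, its growth has not previously been proved for any black hole in four dimensions.

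We now describe the setting and the results; precise definitions follow in Sections~\ref{secprelim} and~\ref{secadm}. We consider a Dirac field of mass~$m$ and charge~$e$ in a spacetime in which a black hole has formed by the time $t=0$. The slices $t=\text{const}$ cross the future horizon $r=r_+$ and reach down to a radius $r_0<r_+$. We identify them by the Killing flow and let $D_t$ be the one-particle density operator of the state on the slice~$t$. The \emph{R\'enyi entropy functions} on $[0,1]$ are
\[ \eta_\kappa(x)=\frac{\log\big(x^\kappa+(1-x)^\kappa\big)}{1-\kappa}\quad(\kappa\ne1),\qquad
\eta_1(x)=-x\log x-(1-x)\log(1-x), \]
and we set them equal to zero outside this interval. Let $\chi_b$ be the characteristic function of $\{r>b\}$. For a quasi-free state, the \emph{entanglement entropy produced across the sphere $r=b$} up to time~$t$ is
\begin{equation}\label{Sdef}
S_\kappa(t,b):=\tr\big(\eta_\kappa(\chi_bD_t\chi_b)-\eta_\kappa(\chi_bD_0\chi_b)\big).
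\end{equation}
The choice $b=r_+$ gives the entropy of the horizon. The two entropies in~\eqref{Sdef} are infinite separately, but their difference is independent of the regularization (Remark~\ref{remreg}). We also consider a quantity which needs no subtraction. For $r_0\le b<c$, let $I(t)$ be the \emph{mutual information} at time~$t$ between everything inside the sphere $r=b$ and everything outside the sphere $r=c$.

Let $\beta$ be the inverse Hawking temperature, and let $\Omega$ and $\Phi$ be the angular velocity and the electric potential of the horizon. We denote by $\Gamma_{kn}(\omega)$ the greybody factor of the angular mode $(k,n)$ at frequency~$\omega$, and by $q(\omega)$ the occupation number of the state at spatial infinity. We set
\begin{gather}
f(\lambda)=\frac1{1+e^{\beta\lambda}},\qquad f_k(\omega)=f(\omega-k\Omega-e\Phi),\notag\\
\sigma_\kappa:=\frac1{2\pi}\int_{|\omega|>m}\sum_{k,n}\Big(\eta_\kappa\big(q+\Gamma_{kn}(f_k-q)\big)-\eta_\kappa(q)\Big)\,d\omega.\label{sigma}
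\end{gather}
Our main result concerns \emph{admissible} states (Definition~\ref{defadm}), that is, Hadamard states which are stationary near spatial infinity. They include the vacuum and the thermal states of a star which is stationary before it collapses, as well as finite excitations of this vacuum.

\begin{Thm}\label{main}
Consider an admissible state in a spacetime which collapses to a non-extreme Kerr-Newman black hole $(m>0)$, to a non-extreme Kerr black hole $(m=0)$, or to a static black hole as in Section~\ref{secgeom} $(m=0)$.
\begin{itemize}
\item[(i)] For all $\kappa>0$ and $b\ge r_0$, the operator in~\eqref{Sdef} is trace class, the expression~\eqref{sigma} converges absolutely, and
\[ \lim_{t\to\infty}\big(S_\kappa(t+s,b)-S_\kappa(t,b)\big)=s\,\sigma_\kappa\qquad\text{for all }s>0. \]
Moreover, $S_\kappa(t,b)=\sigma_\kappa t+o(t)$.
\item[(ii)] Assume in addition that the one-particle density operator $D$ of the whole spacetime has the property that $D-D^2$ lies in all Schatten classes. Then $I(t)$ is finite and
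\[ I(t)=2\sigma_1t+o(t). \]
This holds whether or not the state is quasi-free.
\end{itemize}
\end{Thm}

The assumption in~(ii) says that the state is pure up to a finite amount of entropy. If there is vacuum at infinity, i.e.\ $q=\chi_{(-\infty,0)}$, then
\begin{equation}\label{sigmavac}
\sigma_\kappa=\frac1{2\pi}\int_{|\omega|>m}\sum_{k,n}\eta_\kappa\bigg(\frac{\Gamma_{kn}(\omega)}{1+e^{\beta\,\mathrm{sgn}(\omega)\,(\omega-k\Omega-e\Phi)}}\bigg)\,d\omega\;>\;0.
\end{equation}
For $\kappa=1$ this is the formula of Zurek and Page. The rate depends neither on the sphere, nor on the collapse, nor on the quantum state of the infalling matter.

The paradox arises on a time scale on which the mass changes appreciably. We therefore also consider a model of \emph{evaporation}. We fix masses $M_1>\dots>M_N>0$ and a smooth, compactly supported function $\zeta:[0,\infty)\to[0,1]$ which equals one near $[0,2M_1]$. After the collapse, the metric is
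\begin{equation}\label{evap}
\begin{gathered}
ds^2=\Big(1-\frac{2\mm}r\Big)dv^2-2\,dv\,dr-r^2\,ds^2_{S^2},\\
\mm=M_1-\zeta(r)\big(M_1-M(t)\big).
\end{gathered}
\end{equation}
The function $M(t)$ equals $M_1$ for a time $\ell_1\in\mathbb N_0$. It then passes to $M_2$ within one unit of time along a fixed smooth profile, stays there for a time $\ell_2\in\mathbb N_0$, and so on. The lost mass is deposited in the shell where $\zeta$ varies. In the $i^\text{th}$ phase the geometry is static, with horizon area $\cA_i=16\pi M_i^2$. We let $\sigma^{(i)}_\kappa$ be its rate~\eqref{sigmavac} and set $|\ell|=\sum_i\ell_i$.

\begin{Thm}\label{thmevap}
Let a massless Dirac field start in the vacuum of a stationary star which collapses to the geometry~\eqref{evap}, and let $b<c$ be fixed and sufficiently large. At the end of the last phase, as $|\ell|\to\infty$,
\[ S_\kappa=\sum_{i=1}^N\sigma_\kappa^{(i)}\ell_i+o(|\ell|),\qquad I=2\sum_{i=1}^N\sigma_1^{(i)}\ell_i+o(|\ell|). \]
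If the durations are determined by Hawking's luminosity, as in~\eqref{durations}, and if $\cA_N\le\cA_1/2$, then for all sufficiently small values of Newton's constant~$G$,
\begin{equation}\label{paradox}
\frac I2>\frac{\cA_N}{4G}.
\end{equation}
\end{Thm}

The mutual information of a $d$-dimensional quantum system with any other system is at most $2\log d$. Thus~\eqref{paradox} shows that no system with $e^{\cA_N/4G}$ states can carry the correlations which the black hole has with the radiation. We emphasize that the metric is prescribed in both theorems. We do not solve the semiclassical Einstein equations.

The proofs avoid all estimates on individual modes. The starting point is that a Hadamard state and its time translate differ by a smooth kernel, also on the horizon. As a consequence, $D_s-D_0$ lies in every Schatten class. The entropy produced between the times $t$ and $t+s$ is the response to this one fixed perturbation, seen through a projection which converges strongly as $t\to\infty$. The limit is a trace of the form $\tr(e^{-isH}We^{isH}-W)$, and it can be evaluated from the asymptotics of~$W$ in time. Neither trapping nor superradiance has to be analyzed, and the sum over the angular modes converges automatically.

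The paper is organized as follows. Section~\ref{secprelim} collects the known results which we use. Admissible states are introduced in Section~\ref{secadm}, and the late-time limits are determined in Section~\ref{seclate}. In Section~\ref{secrate} we compute the trace of the limiting operator, and in Section~\ref{secmutual} we reduce the mutual information to such traces. The theorems are proved in Section~\ref{secproof}, and Section~\ref{secconc} discusses open problems. The appendices contain two lemmas on traces and the verification that the states of a star are admissible.

\medskip\noindent
{\bf Units and notation.} We use units in which $\hbar$ and the speed of light are one. A closed subspace and its orthogonal projection are often denoted by the same letter. We write $\SN_p$ for the Schatten classes, $\|.\|_p$ for their quasi-norms, and $\SN:=\bigcap_{p>0}\SN_p$. Throughout, $\nu$ is a fixed number with $0<\nu<\min(1,\kappa)$.

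\section{Preliminaries}\label{secprelim}
\subsection{Entropies of Fermionic States}
We consider even states on the CAR algebra over a separable Hilbert space~$\cH$. The \emph{one-particle density operator} $0\le D\le1$ of a state is defined by $\langle u|Du'\rangle=\langle\Psi^\dagger(u')\Psi(\bar u)\rangle$. For a finite-dimensional subspace $E\subset\cH$, let $S(E)$ be the von Neumann entropy of the reduced density matrix. For the gauge-invariant quasi-free state with density~$D$, one has $S(E)=\tr\eta_1(EDE)$, and similarly for the R\'enyi entropies. The mutual information of two orthogonal closed subspaces $A$ and $B$ is
\begin{equation}\label{Idef}
I(A:B)=\sup\big(S(E)+S(E')-S(E\oplus E')\big),
\end{equation}
where $E\subset A$ and $E'\subset B$ are finite-dimensional. By strong subadditivity~\cite{AM}, the bracket increases with $E$ and~$E'$, and the supremum is the limit along any exhausting sequences. It coincides with Araki's relative entropy of the state with respect to the product of its restrictions; see~\cite{LX}.

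\subsection{The Dirac Equation in Collapse Spacetimes}\label{secgeom}
By a \emph{black hole geometry} we mean one of the following, extended across the future horizon in ingoing coordinates.
\begin{itemize}
\item[(KN)] The Kerr-Newman geometry with $a^2+Q^2<M^2$ and horizons $r_-<r_+$. We assume that $m>0$, or that $m=Q=0$. The electromagnetic potential is stationary, regular on the future horizon and zero at infinity.
\item[(St)] A static metric $F\,d\tau^2-F^{-1}dr^2-r^2ds^2_{S^2}$ with $F=1-2\mm(r)/r$. Here $F$ has exactly one zero~$r_+$, and $\mm>0$ is smooth, constant near $[0,r_+]$ and constant for large~$r$. We assume that $m=0$ and set $\Omega=\Phi=r_-=0$.
\end{itemize}
Let $\tau$ be the Boyer-Lindquist time and $x$ the Regge-Wheeler coordinate, so that $v=\tau+x$ is the advanced time. We choose a time function $t=v-h(r)$ with spacelike level sets, where $h$ is smooth on $(r_-,\infty)$ and $h=x$ for $r\ge r_1$, for some $r_1>r_+$. We fix $r_0\in(r_-,r_+)$.

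A \emph{collapse spacetime} is a globally hyperbolic spin spacetime with a smooth electromagnetic potential which has two properties. First, it contains a region $\cN=\{t>-\delta,\ r>r_0-\delta\}$ of a black hole geometry as a causally convex open subset, for some $\delta>0$. Second, it has a smooth spacelike Cauchy surface which is the union of $\{t=0,\ r>r_0\}$ and a compact set. No field equations are imposed outside~$\cN$.

Let $\cH$ be the Hilbert space of solutions of the Dirac equation, and let $\cL\subset\cH$ be the subspace of solutions whose Cauchy data are supported in $r>r_0$. For $r_-<r<r_+$ the covector $dr$ is timelike, and $r$ decreases along future-directed causal curves. Hence data in $\cL$ determine the solution on $\{t\ge0,\ r>r_0\}$. Restricting it to the slice~$t$ gives a strongly continuous contraction semigroup $T(t)$ on~$\cL$. The adjoint $T(t)^*$ extends data on the slice $t$ by zero and evolves them backwards. It is an isometry by current conservation. We let $D_0$ be the compression of $D$ to~$\cL$ and set
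\[ D_t=T(t)\,D_0\,T(t)^*,\qquad I(t)=I\big(\cH\ominus T(t)^*\chi_b\cL\;:\;T(t)^*\chi_c\cL\big). \]

\subsection{Scattering in the Exterior Region}
Let $\cK$ be the Hilbert space of solutions in the exterior region $r>r_+$ of the black hole geometry, with data on $\tau=0$. The time translations form a unitary group $U(t)=e^{-itH}$ which commutes with the angular momentum~$J$. We set $K=H-\Omega J-e\Phi$.

Data which are compactly supported in $\{t=0,\ r>r_+\}$ generate a solution in $\cK$ of the same norm. In this way $\cE:=\chi_{r_+}\cL$ is also a subspace of~$\cK$. We denote the projection onto $\cE$ by~$\Pi$. For $R\ge r_1$, the projection $\chi_R\le\Pi$ has the same meaning in $\cL$ and in~$\cK$. We have
\begin{equation}\label{embed}
\begin{gathered}
T(t)^*=U(-t)\ \text{ on }\cE\quad(t\ge0),\\
\lim_{t\to\infty}(1-\Pi)\,U(-t)\,u=0\quad\text{for all }u\in\cK.
\end{gathered}
\end{equation}
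For the second relation, note that a compact subset of $\{\tau=0\}$ lies in the future of all sufficiently early slices. Therefore $U(-t)u\in\cE$ for large~$t$ if $u$ has compactly supported data.

The slice $\tau=0$ continues smoothly through the bifurcation sphere, where $y=e^{2\pi x/\beta}$ is a regular coordinate. Let $\mathcal S$ be the restriction of the spinor bundle to this sphere. Using half-densities, radial parallel transport and the Boyer-Lindquist gauge, we identify $\cK$ with $L^2(\R_x\times S^2;\mathcal S)$. Let $\alpha$ be the Hermitian involution of $\mathcal S$ which is the limit, as $x\to-\infty$, of the principal symbol of $H$ at the covector~$dx$. The comparison Hamiltonian at the horizon is
\[ H_0=\alpha\,p_x+\Omega J+e\Phi,\qquad p_x=-i\partial_x. \]
The following theorem is due to Nicolas~\cite{Nicolas} in the case~(St), to H\"afner and Nicolas~\cite{HN} for massless fields in the Kerr geometry, and to Daud\'e~\cite{Daude} for massive charged fields; see also the account in~\cite{Haefner}. These works use spin frames which extend continuously to the bifurcation sphere, and the statement does not depend on the choice of such a frame.

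\begin{Thm}\label{scatter}
The spectrum of $H$ is purely absolutely continuous. For $R\ge r_1$, the strong limits
\[ P^\pm=\lim_{t\to\pm\infty}U(-t)\,\chi_R\,U(t) \]
exist and do not depend on~$R$. They are projections which commute with $H$ and~$J$. The limits
\[ W^\pm w=\lim_{t\to\pm\infty}U(-t)\,e^{-itH_0}w \]
exist for all $w$ with $\alpha w=\mp w$. The operator $W^\pm$ maps this subspace unitarily onto $\ran(1-P^\pm)$ and intertwines $(H_0,J)$ with $(H,J)$.
\end{Thm}

Thus $P^+$ projects onto the solutions which escape to infinity, and $1-P^-$ onto those which emerge from the horizon. By~\eqref{embed}, we have $\ran P^+\subset\cE$, so that $P^+$ is also a projection in~$\cL$. In the spectral representation of $H$, the space $\ran P^+$ lives over $|\omega|>m$. Its fibres have a basis labelled by the angular modes $(k,n)$ of Chandrasekhar's separation of variables, where $J=k$. The operator
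\[ \Gamma:=P^+(1-P^-)P^+ \]
is diagonal in this basis. Its eigenvalues $\Gamma_{kn}(\omega)$ are the transmission probabilities of the radial equation, i.e.\ the \emph{greybody factors} (see~\cite{FKSY, Batic}). They lie in $(0,1]$ because the radial equation conserves the flux.

\subsection{Hadamard States}
We use the microlocal definition of Hadamard states, applied to the two-point function given by~$D$. Such states exist on every globally hyperbolic spin spacetime~\cite{GS}. We need two of their properties.
\begin{itemize}
\item[(H1)] Any two Hadamard two-point functions differ by a smooth kernel~\cite{SV01}.
\item[(H2)] On a spacelike hypersurface, $D$ is locally a pseudo-differential operator of order zero whose full symbol is idempotent. Its principal symbol is the negative spectral projection of the principal symbol of the Dirac Hamiltonian in Gaussian normal coordinates.
\end{itemize}
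Property~(H2) holds by construction for the states in~\cite{GS}. Being local, it carries over to all Hadamard states by~(H1).

\subsection{Estimates in Schatten Classes}
As in~\cite{FL}, we handle the singularities of $\eta_\kappa$ with the following result of Sobolev~\cite[Theorem~2.4]{Sobolev}.

\begin{Thm}\label{sobolev}
Let $n\ge2$, and let $g\in C(\R)\cap C^n(\R\setminus\{x_0\})$ be supported in $[x_0-R,x_0+R]$ and satisfy $|g^{(j)}(x)|\le C_g|x-x_0|^{\gamma-j}$ for $0\le j\le n$. Let $0<\theta<\gamma$, $\theta\le1$ and $(n-\theta)^{-1}<p\le1$. Then for bounded self-adjoint $X$ and~$Y$,
\[ \|g(X)-g(Y)\|_p\le C\,C_g\,R^{\gamma-\theta}\,\big\||X-Y|^\theta\big\|_p, \]
with $C$ independent of $X$, $Y$, $g$ and~$R$.
\end{Thm}

Near $0$ and $1$, the function $\eta_\kappa$ satisfies these bounds for every $\gamma<\min(1,\kappa)$, and the function $\sqrt{x-x^2}$ satisfies them with $\gamma=\frac12$. With a partition of unity we obtain, for $0\le X,Y\le1$,
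\begin{gather}
\|\eta_\kappa(X)-\eta_\kappa(Y)\|_1\le C\,\|X-Y\|_\nu^\nu,\label{hoelder}\\
X-Y\in\SN\quad\Longrightarrow\quad\sqrt{X-X^2}-\sqrt{Y-Y^2}\in\SN.\label{sqrt}
\end{gather}
Moreover, for every $\varepsilon>0$ there is a polynomial $\pi$ with $\pi(x)=\pi(1-x)$ such that, for all $0\le X,Y\le1$,
\begin{equation}\label{poly}
\big\|(\eta_\kappa-\pi)(X)-(\eta_\kappa-\pi)(Y)\big\|_1\le\varepsilon\,\|X-Y\|_\nu^\nu.
\end{equation}
Indeed, smoothly cut off the parts of $\eta_\kappa$ within distance $R$ of $0$ and~$1$. They contribute at most $CR^{\gamma-\nu}\|X-Y\|^\nu_\nu$, where $\nu<\gamma<\min(1,\kappa)$. The rest is smooth and can be approximated by polynomials in $C^2([-1,2])$. To the error, multiplied by a cutoff which equals one on $[0,1]$, we apply Theorem~\ref{sobolev} with $x_0=-2$. Finally we symmetrize the polynomial, using that $\eta_\kappa(x)=\eta_\kappa(1-x)$.

\section{Admissible States and Their Time Evolution}\label{secadm}
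We write $D^\mathrm{ext}=\Pi D_0\Pi$ and regard it as an operator on~$\cK$.

\begin{Def}\label{defadm}
Let $q:\R\to[0,1]$ be a Borel function. An even state is {\bf admissible} with occupation number~$q$ if the following conditions hold.
\begin{itemize}
\item[(a)] Its two-point function is Hadamard.
\item[(b)] For every $s>0$ there is $R$ such that $\chi_R(D_s-D_0)\chi_R\in\SN$.
\item[(c)] For $u\in\ran P^\pm$, we have $\|(D^\mathrm{ext}-q(H))U(t)u\|\to0$ as $t\to\pm\infty$.
\end{itemize}
\end{Def}

Conditions (b) and (c) concern only the neighborhood of spatial infinity. In Appendix~\ref{appstar} we verify them for the states of a stationary star.

\begin{Lemma}\label{pseudolocal}
Let $D$ be the density operator of a Hadamard state on a spacelike hypersurface. If $Z$ is a compact and $Z'$ a closed subset with $Z\cap Z'=\emptyset$, then $\chi_{Z'}D\chi_Z\in\SN$.
\end{Lemma}
\begin{proof}
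Choose $\phi,\phi'\in C^\infty_0$ with values in $[0,1]$ such that $\phi=1$ on~$Z$, $\phi'=1$ near the support of~$\phi$, and $\phi'=0$ on~$Z'$. Since $D^2\le D$,
\[ 0\le\phi D(1-\phi')D\phi\le\phi\,(D-D\phi'D)\,\phi. \]
By (H2), the right side has a smooth, compactly supported kernel, so it lies in~$\SN$. Hence $(1-\phi')^{1/2}D\phi\in\SN$.
\end{proof}

The next proposition is the source of all our ultraviolet bounds.

\begin{Prop}\label{key}
For an admissible state, $R_s:=D_s-D_0$ lies in $\SN$ for every $s\ge0$. Moreover, $\|R_s\|_\nu$ is bounded for $1\le s\le2$.
\end{Prop}
\begin{proof}
The translation by $s$ maps $\cN$ into itself and preserves the Dirac operator. Therefore the translated state is Hadamard on~$\cN$, and by~(H1) the kernel of $R_s$ is smooth on $\{t=0,\ r>r_0-\delta\}$.

Take $R$ as in~(b) and split the slice into the three regions $r_0<r\le R$, $R<r\le R+1$ and $r>R+1$. The blocks of $R_s$ which involve only the first two regions lie in $\SN$ by smoothness. Those which involve only the last two lie in $\SN$ by~(b). The two remaining blocks lie in $\SN$ by Lemma~\ref{pseudolocal}, applied to $D_s$ and $D_0$ separately.

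The identity $R_{t+s}=R_t+T(t)R_sT(t)^*$ shows that $s\mapsto\|R_s\|^\nu_\nu$ is subadditive. This function is finite and lower semicontinuous, and hence bounded on compact subsets of $(0,\infty)$ by~\cite[Theorem~7.4.1]{HP}.
\end{proof}

By~\eqref{hoelder}, the operator in~\eqref{Sdef} is therefore trace class.

\begin{Remark}\label{remreg}
Let $C_j\in\SN$ be contractions such that $C_j$ and $C_j^*$ converge strongly to~$\chi_b$. This covers any cutoff to finitely many modes. Then Lemma~\ref{cont} gives
\[ S_\kappa(t,b)=\lim_{j\to\infty}\big(\tr\eta_\kappa(C_jD_tC_j^*)-\tr\eta_\kappa(C_jD_0C_j^*)\big), \]
where both traces on the right are finite.
\end{Remark}

\section{The Late-Time Limits}\label{seclate}
\subsection{The Limit of the Spatial Projections}
\begin{Lemma}\label{projlimit}
For every $b\ge r_0$, the projections $T(t)^*\chi_bT(t)$ converge strongly to $P^+$ as $t\to\infty$.
\end{Lemma}
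\begin{proof}
For $b\ge r_1$ this is Theorem~\ref{scatter}. The projections are monotone in~$b$, so it suffices to treat $b=r_0$. We begin with $b=r_+$.

The projections $\Pi(t)=U(-t)\Pi U(t)$ decrease in $t$ and dominate~$P^+$. The vectors $u=W^+w$, with $w$ supported in a half line $x\le C$, are dense in $\ran(1-P^+)$. We show that $\Pi(t')u=0$ for large~$t'$.

On the slice $\tau=s$, the solution $u$ agrees, up to an error which vanishes as $s\to\infty$, with a function supported in $x\le C-s$. On this set we have $t=s+x-h(r)\le C'$, with $C'$ independent of large~$s$. Now let $u'$ be generated by compactly supported data on $\{t=t',\ r>r_+\}$ with $t'>C'$. For large $s$, the slice $\tau=s$ meets the support of $u'$ only in the causal future of these data, where $t\ge t'$. Evaluating the scalar product on this slice and letting $s\to\infty$ gives $\langle u'|u\rangle=0$. Hence $\Pi(t')u=0$, and we conclude that $\Pi(t)\to P^+$.

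Now let $b=r_0$. The projections $T(t)^*T(t)$ decrease to a projection which dominates~$P^+$. Let $u$ be in its range and set $u_t=T(t)u$. Then $T(s)^*T(s)u_t=u_t$ for all $s\ge0$. For $\varepsilon>0$, all future-directed causal curves starting in $r\le r_+-\varepsilon$ reach $r=r_0$ within a bounded time. Thus $T(s)(1-\chi_{r_+-\varepsilon})=0$ for large~$s$. Taking adjoints, we get $(1-\chi_{r_+-\varepsilon})u_t=0$. As $\varepsilon$ is arbitrary, $u_t=\Pi u_t$. Hence $u=T(t)^*\Pi\,T(t)u\to P^+u$.
\end{proof}

\subsection{The Limit of the State}
The next proposition expresses the Hawking effect. For stars with a reflecting surface, the effect was proved in~\cite{Bachelot, Haefner}. We need it for general Hadamard states and in norm. The proof follows the scaling idea of Fredenhagen and Haag~\cite{FH}.

\begin{Prop}\label{hawking}
For every Hadamard state and every $u\in\ran(1-P^-)$,
\[ \lim_{t\to\infty}\big\|\big(D^\mathrm{ext}-f(K)\big)U(-t)u\big\|=0. \]
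\end{Prop}
\begin{proof}
Set $u_t=U(-t)u$. As $t\to\infty$, we have $u_t\to0$ weakly. Moreover, $\chi_Ru_t\to0$ for $R\ge r_1$ and $(1-\Pi)u_t\to0$ in norm.

\smallskip\noindent
\underline{First step: Changing the state.} The Kruskal extension of the black hole geometry is globally hyperbolic. It contains~$\cN$, and the continuation $\Sigma'$ of the slice $\tau=0$ is a Cauchy surface. The Boyer-Lindquist potential extends smoothly after a gauge transformation which is proportional to $\tau$ and hence trivial on~$\Sigma'$. We choose a Hadamard state $D'$ on this spacetime, and let $D_0'$ be its density operator on $\{t=0,\ r>r_0\}$.

By (H1) and Lemma~\ref{pseudolocal}, the operator $(D_0-D_0')(1-\chi_R)$ is compact. Hence $(D^\mathrm{ext}-\Pi D'\Pi)u_t\to0$. We also have $(1-\Pi)f(K)u_t\to0$ by~\eqref{embed}. Since $\cK=L^2(\Sigma'\cap\{y>0\})$, it remains to prove that
\begin{equation}\label{toshow}
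\big(\chi_{\{y>0\}}D'-f(K)\big)u_t\to0.
\end{equation}

\noindent
\underline{Second step: Scaling towards the bifurcation sphere.} Write $u=W^-w$ with $\alpha w=w$. Then $u_t=e^{itH_0}w+o(1)$. In the variable $y$, again with half-densities, translations in $x$ become dilations:
\[ e^{itH_0}w=\delta_\lambda\,e^{it(\Omega J+e\Phi)}w,\qquad
(\delta_\lambda w)(y,\cdot)=\lambda^{1/2}w(\lambda y,\cdot),\qquad\lambda=e^{2\pi t/\beta}. \]
We claim that for every $w\in L^2(\R_y\times S^2;\mathcal S)$,
\begin{equation}\label{scaling}
D'\delta_\lambda w=\delta_\lambda\,\chi_{(-\infty,0)}(\alpha p_y)\,w+o(1)\qquad\text{as }\lambda\to\infty,
\end{equation}
where $p_y=-i\partial_y$. By Lemma~\ref{pseudolocal} and weak convergence, we may multiply $D'$ on both sides by a cutoff which equals one near $y=0$. By~(H2) and a partition of unity on~$S^2$, we may then work with a compactly supported operator with symbol $\mathfrak p(y,\vartheta;\xi,\xi')$ of order zero. Here $\vartheta$ are local coordinates on~$S^2$, and smooth remainders are negligible because they are compact.

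Conjugation with $\delta_\lambda$ changes the symbol to $\mathfrak p(y/\lambda,\vartheta;\lambda\xi,\xi')$. By density, we can assume that $w$ is a Schwartz function whose Fourier transform vanishes near $\xi=0$. On the support of this Fourier transform, the rescaled symbol and its $\xi$-derivatives are bounded uniformly in~$\lambda$. The rescaled symbol converges pointwise to the principal symbol at $(0,\vartheta;\xi,0)$, which is $\chi_{(-\infty,0)}(\alpha\xi)$. Integration by parts in $\xi$ gives uniform decay in~$y$, and dominated convergence yields~\eqref{scaling}.

The convergence in~\eqref{scaling} is uniform for $w$ in a compact set. It therefore applies to the relatively compact orbit $\{e^{it(\Omega J+e\Phi)}w\}$.

\smallskip\noindent
\underline{Third step: The thermal factor.} On the subspace $\alpha=1$, the operator in~\eqref{scaling} has the kernel $(2\pi i(y-y'-i0))^{-1}$. We restrict it to $y,y'>0$ and return to the variable~$x$. This gives
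\[ \frac1{2i\beta\sinh\big(\pi(x-x'-i0)/\beta\big)}=\frac1{2\pi}\int_\R\frac{e^{i\xi(x-x')}}{1+e^{\beta\xi}}\,d\xi, \]
which is the kernel of $f(p_x)$. Hence $\chi_{\{y>0\}}D'u_t=e^{itH_0}f(p_x)w+o(1)$. Since $W^-f(p_x)w=f(K)u$, this proves~\eqref{toshow}.
\end{proof}

\section{Trace of the Limiting Operator}\label{secrate}
\begin{Prop}\label{rate}
Consider an admissible state, and let $\kappa,s>0$. Then~\eqref{sigma} converges absolutely. If $E_j$ are projections in $\cL$ which converge strongly to~$P^+$, then
\[ \lim_{j\to\infty}\tr\big(\eta_\kappa(E_jD_sE_j)-\eta_\kappa(E_jD_0E_j)\big)=s\,\sigma_\kappa. \]
If instead $E_j\to0$ strongly, the limit is zero. In both cases the traces are bounded in absolute value by $C\|R_s\|^\nu_\nu$.
\end{Prop}
\begin{proof}
The bound is~\eqref{hoelder}. Let $E$ be the strong limit of the~$E_j$. By Proposition~\ref{key}, the operators $E_jR_sE_j$ converge to $ER_sE$ in trace norm and are bounded in~$\SN_\nu$. By Lemma~\ref{cont}, the traces converge to $\tr(\eta_\kappa(ED_sE)-\eta_\kappa(ED_0E))$. This settles the case $E=0$.

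For $E=P^+$ we work in the space $\ran P^+$, which is invariant under~$U(t)$. We set
\[ d=P^+D^\mathrm{ext}P^+,\qquad d_t=U(t)\,d\,U(-t). \]
By~\eqref{embed}, $P^+D_sP^+=d_s$. Thus the limit equals $\tr(W_s-W)$, where $W=\eta_\kappa(d)$ and $W_t=U(t)WU(-t)$.

Condition~(c) with the upper sign shows that $d_t\to q(H)$ strongly as $t\to-\infty$. For $t\to+\infty$ we decompose $u=P^-u+(1-P^-)u$. We apply condition~(c) with the lower sign to the first summand and Proposition~\ref{hawking} to the second. This gives the strong limit
\[ \lim_{t\to\infty}d_t=P^+\big(q(H)P^-+f(K)(1-P^-)\big)P^+=q(H)+\Gamma\big(f(K)-q(H)\big). \]
As $\eta_\kappa$ is continuous, $W_t$ has the strong limits
\[ W_-=\eta_\kappa\big(q(H)\big),\qquad W_+=\eta_\kappa\Big(q(H)+\Gamma\big(f(K)-q(H)\big)\Big). \]
The fibres of $W_+-W_-$ are diagonal in the basis $(k,n)$, and their entries are the summands in~\eqref{sigma}. Lemma~\ref{flux} now gives both the absolute convergence and the identity $\tr(W_s-W)=s\sigma_\kappa$.
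\end{proof}

\begin{Remark}\label{remgsl}
Let $\tilde\omega=\omega-k\Omega-e\Phi$ and $q'=q+\Gamma_{kn}(f_k-q)$. Let $\mathfrak s(q|f_k)$ be the relative entropy of the probability vectors $(q,1-q)$ and $(f_k,1-f_k)$. A direct computation and convexity give
\begin{equation}\label{gsl}
\begin{split}
\eta_1(q')-\eta_1(q)-\beta\tilde\omega\,(q'-q)&=\mathfrak s(q|f_k)-\mathfrak s(q'|f_k)\\
&\ge\Gamma_{kn}\,\mathfrak s(q|f_k)\ge0.
\end{split}
\end{equation}
By the first law of black hole mechanics, $\beta\tilde\omega(q'-q)$ is the contribution of this mode to the loss of Bekenstein-Hawking entropy. Thus~\eqref{gsl} is the generalized second law in the form known from~\cite{Zurek, FP}. By Theorem~\ref{main}, the matter term in it is the actual rate of change of the entanglement entropy.
\end{Remark}

\section{The Mutual Information}\label{secmutual}
The mutual information involves the interior of the collapsed star, on which we have no information. We now eliminate the interior, using that the state is almost pure. In this section $\eta=\eta_1$.

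\begin{Prop}\label{mutual}
Consider an even state with $D-D^2\in\SN$. Let $\cF=B\oplus C$ be a Hilbert space, and let $V_0,V_1:\cF\to\cH$ be isometries. Set
\[ X_i=V_i^*DV_i,\qquad I_i=I(\cH\ominus V_i\cF:V_iB). \]
Assume that $X_1-X_0\in\SN$ and $B(X_0-X_0^2)B\in\SN$. Then $I_0$ and $I_1$ are finite. With $\Delta(E)=\tr(\eta(EX_1E)-\eta(EX_0E))$, we have
\[ \big|I_1-I_0-\Delta(\cF)-\Delta(B)+\Delta(C)\big|\le c_D, \]
where $c_D$ depends only on~$D$.
\end{Prop}
\begin{proof}
For orthogonal subspaces $A,B\subset\cH$ with $ADB\in\SN$, we set
\begin{equation}\label{ID}
I_D(A:B)=\tr\Big(\eta(ADA)+\eta(BDB)-\eta\big((A+B)D(A+B)\big)\Big).
\end{equation}
The operator is trace class by~\eqref{hoelder}. By Lemma~\ref{cont}, the trace is the limit of the same expression for finite-dimensional subspaces. Hence it is the mutual information of the quasi-free state with density~$D$.

\smallskip\noindent
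\underline{First step: Pure quasi-free states.} Let $D=P$ be a projection. We drop the index~$i$, identify $\cF$ with $V\cF$ and set $A=\cH\ominus\cF$. In block form on $\cF\oplus A$,
\[ P=\begin{pmatrix}X&L\\L^*&Y\end{pmatrix},\qquad LL^*=X-X^2,\quad L^*L=Y-Y^2,\quad LY=(1-X)L. \]
In particular $BL\in\SN$, so that~\eqref{ID} applies. The partial isometry in the polar decomposition of $L$ intertwines $Y$ with $1-X$. It therefore transforms $P$ into
\[ P(X)=\begin{pmatrix}X&\sqrt{X-X^2}\\\sqrt{X-X^2}&1-X\end{pmatrix}\qquad\text{on }\cF\oplus\cF, \]
up to invariant subspaces of the second summands. On these subspaces the operators are projections, so they do not contribute to~\eqref{ID}. Hence $I_i$ can be computed from $P(X_i)$, with $A$ the second copy of~$\cF$.

By~\eqref{sqrt}, $P(X_1)-P(X_0)\in\SN$. We can thus extend the definition of $\Delta$ to all subspaces $E\subset\cF\oplus\cF$ by replacing $X_i$ with $P(X_i)$. Then
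\[ I_1-I_0=\Delta(A)+\Delta(B)-\Delta(A+B). \]
It remains to show that $\Delta(E)=\Delta(1-E)$, because this gives $\Delta(A)=\Delta(\cF)$ and $\Delta(A+B)=\Delta(C)$. By~\eqref{poly}, we may replace $\eta$ by a polynomial in $x-x^2$. Set $L_i=EP(X_i)(1-E)$. The function $x-x^2$ maps the compressions of $P(X_i)$ to $E$ and to $1-E$ into $L_iL_i^*$ and $L_i^*L_i$, respectively. Since $L_1-L_0$ is trace class, cyclicity gives
\[ \tr\big((L_1L_1^*)^j-(L_0L_0^*)^j\big)=\tr\big((L_1^*L_1)^j-(L_0^*L_0)^j\big). \]
This proves the proposition for pure quasi-free states, with $c_D=0$.

\smallskip\noindent
\underline{Second step: Quasi-free states.} Let $P=\chi_{(1/2,1]}(D)$. Then $|D-P|\le2(D-D^2)$, so that $D-P\in\SN$. Hence the assumptions also hold for~$P$. By~\eqref{hoelder}, replacing $D$ by $P$ changes each of the traces by at most a constant times $\|D-P\|^\nu_\nu$.

\smallskip\noindent
\underline{Third step: General states.} For a finite-dimensional subspace $E\subset\cH$, set
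\[ \delta(E)=\tr\eta(EDE)-S(E). \]
The logarithm of a gauge-invariant quasi-free density matrix is quadratic in the field. Therefore $\delta(E)$ is the relative entropy, on the algebra of~$E$, of our state with respect to the quasi-free state with density~$D$. In particular, it is non-negative and increases with~$E$.

The operator $D$ has a basis of eigenvectors, because $D-D^2$ is compact. If $E$ is spanned by eigenvectors, then $\delta(E)\le\tr\eta(D)<\infty$. Every finite-dimensional subspace is a limit of subspaces of such spans, and $\delta$ is continuous. Thus $0\le\delta(E)\le\tr\eta(D)$ for all~$E$. By~\eqref{Idef}, we conclude that $|I(A:B)-I_D(A:B)|\le2\tr\eta(D)$.
\end{proof}

\section{Proof of the Main Results}\label{secproof}
In this section, $E$ stands for one of the projections $\chi_b$, $\chi_c$ or $\chi_b-\chi_c$. We write $S_\kappa(t,E)$ for the trace~\eqref{Sdef} with $\chi_b$ replaced by~$E$.

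\subsection{The Stationary Black Hole}
\begin{proof}[Proof of Theorem~\ref{main}]
The operator $T(t)^*E$ is a partial isometry with final projection $E(t)=T(t)^*ET(t)$. Since $D_{t+s}=T(t)D_sT(t)^*$, it follows that
\[ S_\kappa(t+s,E)-S_\kappa(t,E)=\tr\Big(\eta_\kappa\big(E(t)D_sE(t)\big)-\eta_\kappa\big(E(t)D_0E(t)\big)\Big). \]
By Lemma~\ref{projlimit}, $E(t)$ converges strongly to $P^+$ for $E=\chi_b$ and $E=\chi_c$, and to zero for $E=\chi_b-\chi_c$. By Proposition~\ref{rate}, the increments converge to $s\sigma_\kappa$ and to zero, respectively. The increments with $s=1$ are bounded, and $S_\kappa(t,E)$ is bounded for $1\le t\le2$ by Proposition~\ref{key}. Summing the increments gives
\begin{equation}\label{linear}
\begin{gathered}
S_\kappa(t,\chi_b)=\sigma_\kappa t+o(t),\qquad S_\kappa(t,\chi_c)=\sigma_\kappa t+o(t),\\
S_\kappa(t,\chi_b-\chi_c)=o(t).
\end{gathered}
\end{equation}
This proves~(i).

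For~(ii) we apply Proposition~\ref{mutual} with $\cF=\chi_b\cL$, $B=\chi_c\cL$, the inclusion $V_0$ and $V_1=T(t)^*$. Then $X_1-X_0=\chi_bR_t\chi_b\in\SN$. On~$\cH$ we have
\[ B(X_0-X_0^2)B=\chi_c(D-D^2)\chi_c+\chi_cD(1-\chi_b)D\chi_c. \]
This lies in $\SN$ by Lemma~\ref{pseudolocal}, because the complement of $\{r>b\}$ in the Cauchy surface is compact. Therefore
\[ I(t)=S_1(t,\chi_b)+S_1(t,\chi_c)-S_1(t,\chi_b-\chi_c)+O(1), \]
and the claim follows from~\eqref{linear}.
\end{proof}

\subsection{The Evaporating Black Hole}
In the geometry~\eqref{evap} we choose $r_0<2M_N$. We take $t=v-h(r)$, where $h'=1$ on the support of $\zeta$ and $h$ is the Regge-Wheeler coordinate of the mass $M_1$ for $r\ge r_1$. Here $r_1$ lies beyond the support of~$\zeta$. With a convex interpolation of $h'$ in between, all slices are spacelike. Each phase is a geometry of type~(St), and its objects carry the index~$i$. We take $r_1<b<c$.

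Let $Y_i:\cL_i\to\cL_{i+1}$ be the evolution through the $i^\text{th}$ transition. Like $T_i(t)$, it is a contraction whose adjoint is an isometry. At the end of the last phase, the density operator is
\[ D(\ell)=V_\ell\,D_0\,V_\ell^*,\qquad V_\ell=T_N(\ell_N)\,Y_{N-1}\cdots Y_1\,T_1(\ell_1). \]
Hawking's luminosity in the $i^\text{th}$ phase is
\[ L_i=\frac1{2\pi}\int_\R\sum_{k,n}\frac{|\omega|\,\Gamma^{(i)}_{kn}(\omega)}{1+e^{\beta_i|\omega|}}\,d\omega,\qquad\beta_i=8\pi M_i. \]
Integrating~\eqref{gsl} with $q=\chi_{(-\infty,0)}$ gives $0<\beta_iL_i<\sigma_1^{(i)}$. By the first law, this luminosity lowers the Bekenstein-Hawking entropy at the rate $\beta_iL_i$. The corresponding durations are
\begin{equation}\label{durations}
\ell_i=\bigg\lfloor\frac{\cA_i-\cA_{i+1}}{4G\,\beta_iL_i}\bigg\rfloor\quad(i<N),\qquad\ell_N=0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmevap}]
We set $S_\kappa(\ell,E)=\tr(\eta_\kappa(ED(\ell)E)-\eta_\kappa(ED_0E))$. For $\ell=0$ we have $E(D(0)-D_0)E\in\SN$. This follows as in Proposition~\ref{key}, because the geometry is stationary for $r>r_1$. We pass from $0$ to $\ell$ in unit steps, raising first the last duration, then the one before it, and so on.

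Consider the step from $(0,\dots,0,j,\ell_{i+1},\dots,\ell_N)$ to the same vector with $j+1$ in the $i^\text{th}$ place. Let $D^{(i)}$ be the density operator at the beginning of the $i^\text{th}$ phase when all earlier durations vanish. It does not depend on~$\ell$. By Proposition~\ref{star}, it satisfies Definition~\ref{defadm} for the $i^\text{th}$ geometry with $q=\chi_{(-\infty,0)}$. This is all that was used in Sections~\ref{secadm}--\ref{secrate}. Let $V'$ be the evolution after the $i^\text{th}$ phase. As in the previous proof, the increment of $S_\kappa(\ell,E)$ is
\begin{equation}\label{step}
\begin{gathered}
\tr\Big(\eta_\kappa\big(E_j\,T_i(1)D^{(i)}T_i(1)^*E_j\big)-\eta_\kappa\big(E_jD^{(i)}E_j\big)\Big),\\
\text{where}\quad E_j=T_i(j)^*\,V'^*\,E\,V'\,T_i(j).
\end{gathered}
\end{equation}

We claim that for $E=\chi_b$ and $E=\chi_c$, the projections $E_j$ converge strongly to $P_i^+$ as $j\to\infty$, uniformly in the later durations. If $u\perp\ran P_i^+$, then $T_i(j)u\to0$ by Lemma~\ref{projlimit} with $b=r_0$. Hence $E_ju\to0$ uniformly.

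Now let $u\in\ran P_i^+$ and $u_s=U_i(s)u=T_i(s)u$. Choose a smooth function $\psi(r)$ which is supported in $r>r_1$ and equals one for large~$r$. For every phase $l$ and every $\varrho\in C^\infty_0(\R)$,
\[ H_l\,\psi\varrho(H_i)-\psi\varrho(H_i)\,H_i=[H_i,\psi]\,\varrho(H_i). \]
This operator is trace class, because $[H_i,\psi]$ is a compactly supported multiplication operator and $H_i$ is elliptic. By Pearson's theorem~\cite[Theorem~XI.7]{RS} and density, $U_l(-s)\psi u_s$ converges as $s\to\infty$. The Cauchy criterion then gives
\[ \lim_{j\to\infty}\ \sup_{s\ge0}\|U_l(s)\psi u_j-\psi u_{j+s}\|=0. \]
The same holds with $T_l(s)$ in place of $U_l(s)$. Indeed, $\Pi_lT_l(s)=\Pi_lU_l(s)$ on~$\cE_l$, the operator $T_l(s)$ is a contraction, and $\|\psi u_{j+s}\|\to\|u\|$. For the transitions, finite speed of propagation gives $Y_l\psi u_j-\psi u_{j+1}\to0$.

Composing these finitely many relations, we obtain $V'u_j=\psi u_{j+s}+o(1)$, where $s$ is the total later time and the error is uniform. Hence $\|E_ju\|\to\|u\|$, that is, $E_ju\to u$ uniformly. This proves the claim. For $E=\chi_b-\chi_c$ it follows that $E_j\to0$.

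By Proposition~\ref{rate}, the increments~\eqref{step} are bounded. They converge to $\sigma^{(i)}_\kappa$ for $E=\chi_b,\chi_c$ and to zero for $E=\chi_b-\chi_c$. The convergence is uniform, because the claim applies to any sequence of later durations. Summing the increments gives the formula for~$S_\kappa$. The formula for $I$ follows from Proposition~\ref{mutual} with $V_1=V_\ell^*$, exactly as before.

Finally, for the durations~\eqref{durations},
\[ \lim_{G\to0}\;4G\,\frac I2=\sum_{i<N}\frac{\sigma_1^{(i)}}{\beta_iL_i}\,(\cA_i-\cA_{i+1})>\cA_1-\cA_N\ge\cA_N. \]
This proves~\eqref{paradox}.
\end{proof}

\section{Conclusions and Outlook}\label{secconc}
We have shown that a radiating black hole becomes entangled with its exterior at the rate~\eqref{sigma}. The ultraviolet divergence of the horizon entropy, whose mode-wise form was computed in~\cite{FL}, does not depend on time and drops out. In the remaining part no selection of occupied angular modes is needed, because the greybody factors make the sum converge. If the mass decreases according to Hawking's luminosity, the entanglement overtakes the Bekenstein-Hawking entropy. Thus, for the free Dirac field in the geometries~\eqref{evap}, the paradox cannot be attributed to the s-wave approximation, to a regularization, or to neglected correlations between the emitted quanta.

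Several questions remain open. The first is to replace~\eqref{evap} by a solution of the semiclassical Einstein equations, in which the mass loss propagates to infinity. The second concerns the error term: a rate of convergence in Lemma~\ref{projlimit} should improve $o(t)$. Third, the linear bound $\|D_t-D_0\|^\nu_\nu\le Ct$ does not use that the horizon is non-degenerate, so that extreme black holes should be accessible once Section~\ref{seclate} is adapted to them. Finally, for bosonic fields around rotating black holes there is no positive conserved norm, and the contraction semigroup would have to be replaced by another structure.

\appendix
\section{Two Technical Results on Traces}
\begin{Lemma}\label{cont}
Let $0\le X_j,Y_j\le1$. Assume that $X_j\to X$ strongly, that $Y_j-X_j\to Y-X$ in trace norm, and that $Y-X$ and the operators $Y_j-X_j$ form a bounded set in~$\SN_\nu$. Then
\[ \lim_{j\to\infty}\tr\big(\eta_\kappa(Y_j)-\eta_\kappa(X_j)\big)=\tr\big(\eta_\kappa(Y)-\eta_\kappa(X)\big). \]
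\end{Lemma}
\begin{proof}
By~\eqref{poly}, it suffices to treat monomials. In the sum
\[ Y_j^n-X_j^n=\sum_{l=0}^{n-1}Y_j^l\,(Y_j-X_j)\,X_j^{n-1-l}, \]
the middle factor converges in trace norm. The outer factors are self-adjoint and converge strongly. Hence each summand converges in trace norm.
\end{proof}

The next lemma is a discrete-time version of the computation behind the Landauer-B\"uttiker formula~\cite{AJPP}. For the corresponding entropy rates in mesoscopic conductors see~\cite{KL}.

\begin{Lemma}\label{flux}
Let $H$ have purely absolutely continuous spectrum, and represent it as multiplication by $\omega$ on a direct integral over $(\R,d\omega)$. Let $W$ be bounded and self-adjoint, and set $W_t=e^{-itH}We^{itH}$. Assume that $W_s-W$ is trace class for some $s>0$, and that $W_t\to W_\pm$ weakly as $t\to\pm\infty$. Then the fibres of $W_+-W_-$ are trace class almost everywhere, their trace norms are integrable, and
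\[ \tr(W_s-W)=\frac s{2\pi}\int_\R\tr\,(W_+-W_-)(\omega)\,d\omega. \]
\end{Lemma}
\begin{proof}
The operators $W_\pm$ commute with $e^{-itH}$ and are therefore decomposable. Write $W_s-W=\sum_j\lambda_j|e_j\rangle\langle e_j|$ with orthonormal $e_j$ and $\sum_j|\lambda_j|<\infty$. Let $u(\omega)$ be bounded and supported in an interval of length $2\pi/s$. Telescoping and Parseval's identity for Fourier series give
\begin{align*}
\langle u|(W_+-W_-)u\rangle&=\sum_{n\in\mathbb Z}\sum_j\lambda_j\Big|\int e^{-ins\omega}\langle u(\omega)|e_j(\omega)\rangle\,d\omega\Big|^2\\
&=\frac{2\pi}s\sum_j\lambda_j\int|\langle u(\omega)|e_j(\omega)\rangle|^2\,d\omega,
\end{align*}
and all sums converge absolutely. As $u$ is arbitrary,
\[ (W_+-W_-)(\omega)=\frac{2\pi}s\sum_j\lambda_j\,|e_j(\omega)\rangle\langle e_j(\omega)|\qquad\text{almost everywhere.} \]
Taking traces and using $\int\|e_j(\omega)\|^2d\omega=1$ gives the result.
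\end{proof}

\section{The States of a Stationary Star}\label{appstar}
We say that a collapse spacetime starts from a \emph{stationary star} if two conditions hold. For $r>R_*$, it coincides with the final black hole geometry at all times. For $t<t_*$, its metric and potential are invariant under a timelike Killing field which equals $\partial_t$ for $r>R_*$. Let $H_*$ be the Dirac Hamiltonian of this stationary phase. The \emph{vacuum} of the star is the pure quasi-free state with $D=\chi_{(-\infty,0)}(H_*)$.

\begin{Prop}\label{star}
Let $q(\omega)=(1+e^{\beta_*(\omega-\mu)})^{-1}$ with $\beta_*>0$, or let $q=\chi_{(-\infty,\mu)}$, where $\mu\in\R$. Then the quasi-free state with $D=q(H_*)$ is admissible with occupation number~$q$.
\end{Prop}
\begin{proof}
Ground states and thermal states of stationary spacetimes are Hadamard~\cite{SV00}; the constant $\mu$ can be absorbed in the potential. The Hadamard property propagates, which gives~(a).

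Let $s\ge0$. If $R$ is large, data on the slice $s$ which are supported in $r>R$ remain in $r>R_*$ when they are evolved back into the stationary phase. Their evolution is then given by $H_*$, which commutes with $q(H_*)$. Hence
\begin{equation}\label{far}
\chi_RD_s\chi_R=\chi_R\,q(H_*)\,\chi_R.
\end{equation}
Thus~(b) holds, and the operator in~(b) even vanishes.

For~(c), let $u\in\ran P^\pm$ and $u_t=U(t)u$, and let $t\to\pm\infty$. Then $(1-\chi_R)u_t\to0$ for every $R\ge r_1$. Let $\psi(r)$ be smooth, supported in $r>\max(R_*,r_1)$ and equal to one for large~$r$. By finite speed of propagation, $e^{-isH_*}\psi u_t-\psi U(s)u_t\to0$ for every~$s$. Fourier transformation gives
\[ \varrho(H_*)\psi u_t-\psi\varrho(H)u_t\to0\qquad\text{for all }\varrho\in C^\infty_0(\R). \]
If $\varrho$ vanishes near $\mu$, this applies to both $\varrho$ and $q\varrho$. Therefore
\[ q(H_*)\,\psi\varrho(H)u_t-\psi\,q(H)\varrho(H)u_t\to0. \]
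The vectors $\varrho(H)u$ are dense in $\ran P^\pm$, because $H$ has no eigenvalues. Hence $q(H_*)\psi u_t-\psi q(H)u_t\to0$ for every $u\in\ran P^\pm$. By~\eqref{far}, this gives $\chi_R(D^\mathrm{ext}-q(H))u_t\to0$ for large~$R$.

Finally, $(1-\chi_R)q(H)u_t\to0$ because $q(H)u\in\ran P^\pm$. Likewise $(1-\chi_R)D^\mathrm{ext}u_t\to0$, because $(1-\chi_R)D_0\chi_{R+1}$ is compact by Lemma~\ref{pseudolocal} and $u_t\to0$ weakly.
\end{proof}

Conditions (b) and (c), as well as the assumption in Theorem~\ref{main}\,(ii), are stable under perturbations of $D$ in~$\SN$. Consider an even state obtained from the vacuum by applying a polynomial in the field operators, smeared with test functions. Its density operator differs from that of the vacuum by an operator of finite rank with smooth kernel. Both parts of Theorem~\ref{main} therefore apply to all these states, with the same rate~\eqref{sigmavac}.

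\end{document}
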